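\documentclass{article}
\title{Rigidity of unstable foliations for Anosov actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\ww}{\mathfrak{w}}
\newcommand{\Ws}{W^s}
\newcommand{\Wu}{W^u}
\newcommand{\Wcs}{W^{cs}}
\newcommand{\inv}{^{-1}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
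\newtheorem{question}[thm]{Question}

\theoremstyle{remark}
\newtheorem*{remark}{\bf Remark}
\newtheorem*{defn}{\bf Definition}

\begin{document}

\maketitle

\begin{abstract}
If two Anosov actions of unimodular Lie groups have homeomorphic unstable
foliations with a dense leaf, then the groups are locally isomorphic and the
actions are topologically conjugate. This applies to $\R^k$-actions of every
rank and to compact extensions. It fails without unimodularity.

The proof shows that the transverse symmetries of such a foliation form a Lie
group. Every flow which expands the foliation is conjugate to a one-parameter
subgroup of this group.
\end{abstract}

\section{Introduction}

An unstable foliation is constructed from a dynamical system, but as a
topological object it carries no time parameter, and no record of the group
that was acting. We ask whether the system can nonetheless be recovered from
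it. Two foliations are \emph{equivalent} if some homeomorphism takes the leaves
of one onto the leaves of the other.

Let $X$ be a locally free $C^1$ action of a connected Lie group $G$ on a closed
connected manifold $M$, and let $a$ be a central element of the Lie algebra
$\g$. Write $a^t = X^{\exp(ta)}$. We call the action \emph{Anosov} if there is a
continuous $a^t$-invariant splitting
\[
    TM = E^s \oplus E^c \oplus E^u, \qquad E^u \ne 0,
\]
in which $E^c$ is tangent to the orbits of $G$, $E^s$ is uniformly contracted
by $a^t$, and $E^u$ is uniformly expanded. The element $a$ is part of the data.
The \emph{unstable foliation} $\Wu$ is the foliation tangent to $E^u$. For
$G=\R$ it is the strong unstable foliation of an Anosov flow.

B.~Marcus proved that geodesic flows of closed negatively curved surfaces with
equivalent unstable foliations are conjugate up to a constant rescaling of
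time, and asked whether this holds for Anosov flows in general \cite{Marcus}.
His theorem, found again by R.~Abe \cite{Abe}, is a topological counterpart of
M.~Ratner's rigidity theorem for horocycle flows \cite{Ratner}. Recently,
S.~Burniol Clotet answered the question for transitive flows in dimension three
\cite{Burniol}. A.~Gogolev then treated transitive flows in higher dimensions
for which either $\dim E^s=1$, or a local non-integrability condition called
$su$-non-degeneracy holds \cite{Gogolev}. He also treated compact extensions
under the second condition, and left open what happens in the degenerate case.
When both foliations are homogeneous, there are rigidity theorems of
D.~Benardete \cite{Benardete} and D.~Witte \cite{Witte}. We know of no earlier
result for non-homogeneous actions of higher rank.

Our main result answers Marcus's question for actions of any rank, with no
condition on dimension, regularity, or integrability of the bundles.

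\begin{thm} \label{main}
Suppose $X$ and $Y$ are Anosov actions of connected unimodular Lie groups $G$
and $H$ on closed connected manifolds $M$ and $N$, and that their unstable
foliations are equivalent and have a dense leaf. Lift the actions to the
universal covering groups. Then there are an isomorphism
$\alpha:\tilde H \to \tilde G$ and a homeomorphism $\psi:N \to M$ such that
\[
    \psi \circ Y^h = X^{\alpha(h)} \circ \psi
    \quad \text{for all } h \in \tilde H.
\]
Moreover, $\psi$ takes unstable leaves onto unstable leaves.
\end{thm}

Unimodularity is necessary. Section \ref{examples} gives Anosov actions of
groups of dimensions two and five with the same unstable foliation.

The proofs in \cite{Burniol} and \cite{Gogolev} proceed by showing that an
equivalence must also respect the weak unstable foliations. This is false in
general, already for flows. We instead collect the possible failures into a
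group. Given transverse foliations $W$ and $F$, let $\Sym(W,F)$ consist of the
homeomorphisms that are isotopic to the identity through homeomorphisms which
permute the leaves of $W$ and preserve each leaf of $F$. Its topology is
described in Section \ref{symmetries}.

\begin{thm} \label{lie}
If $W$ and $F$ are transverse foliations of a closed connected manifold and $W$
has a dense leaf, then $\Sym(W,F)$ is a Lie group of dimension at most the
codimension of $W$. Up to local isomorphism, it depends only on the equivalence
class of $W$.
\end{thm}

For an Anosov action we take $W=\Wu$ and $F=\Wcs$, the foliation tangent to
$E^s \oplus E^c$. Then $\Sym=\Sym(\Wu,\Wcs)$ contains the maps $X^g$, and so its
Lie algebra $\s$ contains $\g$.

\begin{thm} \label{split}
Suppose the unstable foliation of an Anosov action has a dense leaf. Then
$\s = \g \oplus \vv$, where $\g = \ker(\ad a)$, and $\vv$ is a nilpotent ideal on
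which every eigenvalue of $\ad a$ has negative real part.
\end{thm}

Two actions with the same unstable foliation thus give two splittings of one
Lie algebra. Theorem \ref{main} comes from showing that these splittings are
conjugate.

The group $\Sym$ also accounts for systems which are not assumed to be Anosov.
Say that a $C^1$ flow \emph{expands} a foliation if it permutes the leaves and
uniformly expands their tangent spaces. For instance, a partially hyperbolic
flow expands its strong unstable foliation.

\begin{thm} \label{flows}
Suppose the unstable foliation $\Wu$ of an Anosov action $X$ of $G$ has a dense
leaf, and that $Y$ is a flow on a closed manifold which expands a foliation
equivalent to $\Wu$. Then $Y$ is topologically conjugate to a one-parameter
subgroup of $\Sym$.

If $G = \R \times K$ with $K$ compact and $a$ generates the first factor, then
$Y$ is topologically conjugate to the flow $X^{(\lambda t,\kappa(t))}$ for some
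$\lambda>0$ and some one-parameter subgroup $\kappa$ of $K$.
\end{thm}

When there is no Anosov model at all, the possible flows still depend on only
finitely many parameters.

\begin{thm} \label{moduli}
Suppose $W$ has a dense leaf and a transverse foliation $F$. To each flow $Y$
expanding a foliation $W'$, together with an equivalence from $W'$ to $W$, one
can associate an element of the Lie algebra of $\Sym(W,F)$ so that flows with the
same element are topologically conjugate.
\end{thm}

All of these results use a dense leaf. They do not cover constant-time
suspensions, whose symmetry group is infinite-dimensional.

\begin{question}
Does Theorem \ref{main} hold for Anosov $\R^k$-actions with no dense unstable
leaf?
\end{question}

Section \ref{apps} lists some consequences. Theorem \ref{lie} is proved in
Section \ref{symmetries}, Theorem \ref{split} in Section \ref{splittings}, and
the remaining theorems in Section \ref{shadowing}.

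\section{Applications} \label{apps}

Abelian groups are unimodular, so Theorem \ref{main} shows that the rank of an
action is a topological invariant of its unstable foliation.

\begin{cor}
If Anosov actions of $\R^k$ and $\R^l$ have equivalent unstable foliations with
a dense leaf, then $k=l$ and the actions are topologically conjugate after a
linear change of the parameter.
\end{cor}

As an instance, take the Weyl chamber flow of a closed irreducible locally
symmetric manifold of non-compact type, with $a$ regular. Its unstable foliation
is the horospherical foliation, which has a dense leaf by Moore's ergodicity
theorem \cite{Moore}. Any Anosov $\R^l$-action with an equivalent unstable
foliation is therefore conjugate to the Weyl chamber flow. No irreducibility,
invariant volume, or further Anosov element is required of that action.

For a transitive Anosov flow, either every strong unstable leaf is dense or the
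flow is a constant-time suspension \cite{Plante}. Theorem \ref{flows} with $K$
trivial gives the following.

\begin{cor}
Let $X$ be a transitive Anosov flow which is not a constant-time suspension.
Any partially hyperbolic flow whose strong unstable foliation is equivalent to
that of $X$ is conjugate to $X^{\lambda t}$ for some $\lambda>0$.
\end{cor}

Gogolev asks in \cite{Gogolev} whether the degenerate alternative in his results
can be promoted to joint integrability of $E^s$ and $E^u$. The corollary shows
that it can: the conjugacy exists unless $X$ is a constant-time suspension.

Next, suppose a flow on a connected principal $K$-bundle commutes with the
compact group $K$ and covers an Anosov flow. Together with the identity
component $K^0$, it defines an Anosov action of $\R\times K^0$. Theorem
\ref{flows} then gives the conclusion of \cite[Theorem 5]{Gogolev} without the
hypotheses of $su$-non-degeneracy and dynamical coherence made there, and with
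one dense leaf in place of minimality. If the second flow is also a compact
extension, Theorem \ref{main} shows that the two structure groups have
isomorphic Lie algebras.

Finally, the strong unstable foliation of a dynamically coherent partially
hyperbolic flow is transverse to its center-stable foliation. If it has a dense
leaf, Theorem \ref{moduli} describes all partially hyperbolic flows sharing this
foliation, up to conjugacy, by at most $\dim E^s + \dim E^c$ real parameters.

\section{Symmetries} \label{symmetries}

From here on, manifolds are closed, connected, and Riemannian. Foliations are
continuous, with $C^1$ leaves tangent to a continuous subbundle. Two foliations
are \emph{transverse} if these subbundles are complementary. We write $d$ for
distance in the manifold and $d_W$ for distance along a leaf of $W$.

We use two standard facts. There are constants $r>0$ and $C \ge 2$ for which the
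following hold.
\begin{enumerate}
\item[(F1)] If $x$ and $y$ are joined by a path of diameter less than $r$ lying
in a leaf of a given foliation $W$, then $d_W(x,y) \le 2\,d(x,y)$.
\item[(F2)] If $W$ and $F$ are transverse, then for any $x$ and $y$ there is at
most one point $z$ with $d_F(x,z)<r$ and $d_W(y,z)<r$. When $d(x,y)<r/C$, there
is such a point, denoted $[x,y]$. It depends continuously on $(x,y)$, and both
distances are at most $C\,d(x,y)$.
\end{enumerate}
In (F1) the path need only be continuous as a map into the manifold. A leaf
meets a foliation chart in countably many plaques, so such a path cannot pass
from one plaque to another. Set $\epsilon_0 = r/(100C)$.

Let $\Aut(W)$ be the group of equivalences from $W$ to itself, and put
$\|f\| = \sup_x d(x,fx)$. Note that $\|f\inv\| = \|f\|$ and
$\|fg\| \le \|f\|+\|g\|$. For an equivalence $\varphi$ from $W'$ to $W$, define
\[
    \Lambda(\varphi) = \sup \frac{1+d_W(\varphi x,\varphi y)}{1+d_{W'}(x,y)},
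\]
where the supremum is over pairs of points on a common leaf. This quantity is
submultiplicative under composition.

\begin{lemma} \label{qi}
Every equivalence $\varphi$ is uniformly continuous for the leaf metrics, and
$\Lambda(\varphi)<\infty$. On the set of $f\in\Aut(W)$ with $\|f\|<r/4$, the
function $\Lambda$ is bounded, and
\begin{equation} \label{small}
    d_W(fx,fy) \le 2\,d_W(x,y) + 4\|f\|
    \quad \text{whenever } d_W(x,y)<r/4.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\eta>0$ so that $\varphi$ takes paths of length less than $\eta$ to paths
of diameter less than $r$. If $d_{W'}(x,y)<\eta$, then (F1) gives
$d_W(\varphi x,\varphi y) \le 2\,d(\varphi x,\varphi y)<2r$. This proves uniform
continuity, and subdividing longer paths bounds $\Lambda(\varphi)$ in terms of
$\eta$ and $r$. If $\|f\|<r/4$, we may take $\eta=r/4$, and \eqref{small} follows
from $d(fx,fy) \le d(x,y)+2\|f\|$.
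\end{proof}

\begin{defn}
Two maps $f$ and $g$ into a manifold foliated by $W$ are \emph{leafwise close},
written $f \approx g$, if $fx$ and $gx$ always lie on a common leaf and
$d_W(fx,gx)$ is bounded.
\end{defn}

By Lemma \ref{qi}, this relation survives composition on either side with an
equivalence. In particular, it is compatible with products in $\Aut(W)$.

Now fix transverse foliations $W$ and $F$ on $M$, and a point $y_0$ whose
$W$-leaf is dense.

\begin{defn}
An \emph{admissible path} is a uniformly continuous path $(g_t)_{t\in[0,1]}$ in
$\Aut(W)$ with $g_0=\id$, such that every $g_t$ preserves each leaf of $F$. The
group $\Sym=\Sym(W,F)$ consists of the endpoints $g_1$ of admissible paths. Let
$U_\epsilon\subset\Sym$ be the set of endpoints of admissible paths with
$\sup_t\|g_t\|<\epsilon$.
\end{defn}

We have $U_\epsilon\inv = U_\epsilon$ and
$U_\epsilon U_\epsilon \subset U_{2\epsilon}$. Given $g\in\Sym$ and $\epsilon$,
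uniform continuity of $g$ gives $\delta$ with
$gU_\delta g\inv\subset U_\epsilon$. Hence the sets $U_\epsilon$ are a
neighborhood basis at the identity for a group topology on $\Sym$. It is finer
than the uniform topology, so it is Hausdorff and $\Sym$ acts continuously on
$M$. An admissible path is continuous in this topology, since
$g_sg_t\inv\in U_\epsilon$ when $s$ is near $t$. Therefore $\Sym$ is connected
and locally arcwise connected. By (F1),
\begin{equation} \label{track}
    d_F(x,gx) \le 2\epsilon
    \quad \text{for all } g\in U_\epsilon,\ \epsilon\le\epsilon_0.
\end{equation}

The next lemma adapts the treatment of centered times in \cite{Gogolev}.

\begin{lemma} \label{free}
If $g\in U_{\epsilon_0}$ fixes $y_0$, then $g=\id$.
\end{lemma}

\begin{proof}
Suppose $gy=y$ and $d_W(y,y')\le\epsilon_0$. Then \eqref{small} gives
$d_W(y',gy')\le 7\epsilon_0$, and \eqref{track} gives
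$d_F(y',gy')\le 2\epsilon_0$. By the uniqueness in (F2), $gy'=y'$. The fixed set
of $g$ thus contains the leaf through $y_0$, and it is closed.
\end{proof}

\begin{thm}[Gleason--Palais {\cite[Theorem 7.2]{GP}}] \label{gp}
A locally arcwise connected topological group whose compact metrizable
subspaces have bounded dimension is a Lie group.
\end{thm}

\begin{prop} \label{islie}
The group $\Sym$ is a Lie group of dimension at most $q$, the codimension of $W$.
\end{prop}

\begin{proof}
By Lemma \ref{free}, the continuous map $g\mapsto gy_0$ is injective on
$U_{\epsilon_0/2}$. By \eqref{track}, its image lies in a compact subset of the
$q$-dimensional leaf $F(y_0)$. So every compact subset of $U_{\epsilon_0/2}$ has
dimension at most $q$. A compact metrizable subset of $\Sym$ is a finite union of
translates of such sets, and has dimension at most $q$ by the sum theorem of
dimension theory. Apply Theorem \ref{gp}.
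\end{proof}

A small element of $\Aut(W)$ need not preserve the leaves of $F$, but it can be
corrected along $W$. This correction appears in \cite{Burniol} and
\cite{Gogolev}; we need the fact that it respects composition. For
$f\in\Aut(W)$ with $\|f\|<r/C$, define
\[
    \bar f(x) = [x,fx].
\]
Then $\bar f$ depends continuously on $f$, $\bar f\approx f$, and
$\|\bar f\|\le C\|f\|$.

\begin{lemma} \label{bar}
If $f,g\in\Aut(W)$ and $\|f\|,\|g\|<\epsilon_0$, then
$\bar f\,\bar g=\overline{fg}$. The map $\bar f$ lies in $\Aut(W)$ and preserves
each leaf of $F$.
\end{lemma}

\begin{proof}
Let $z=\bar f\bar g x$. Then $d_F(x,z)\le 2C\epsilon_0<r$, and by \eqref{small},
\[
    d_W(z,fgx) \le d_W(\bar f\bar gx,f\bar gx)+d_W(f\bar gx,fgx)
    \le 3C\epsilon_0+4\epsilon_0<r.
\]
Hence $z=[x,fgx]$. Taking $g=f\inv$, and then exchanging $f$ and $f\inv$, shows
that $\bar f$ is a homeomorphism. It preserves each leaf of $F$ by construction,
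and it permutes the leaves of $W$ just as $f$ does.
\end{proof}

\begin{prop} \label{transport}
Let $\varphi:N\to M$ be an equivalence from $W'$ to $W$, and let $Y$ be a
continuous action on $N$ of a connected, simply connected Lie group $H$ by
elements of $\Aut(W')$. Then there is a continuous homomorphism
$\bar Y:H\to\Sym$, equal to $h\mapsto\overline{\varphi Y^h\varphi\inv}$ near the
identity, with
\[
    \varphi Y^h\varphi\inv \approx \bar Y^h \quad \text{for every } h\in H.
\]
\end{prop}

\begin{proof}
The formula takes a short path in $H$ starting at the identity to an admissible
path of small norm. By Lemma \ref{bar}, it defines a continuous local
homomorphism into $\Sym$. This extends to $H$ because $H$ is simply connected.
The relation $\approx$ holds near the identity and is compatible with products.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lie}]
After Proposition \ref{islie}, only the last assertion remains. Let $\varphi$ be
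an equivalence from $W'$ to $W$, and let $F'$ be transverse to $W'$. As above,
\[
    g\mapsto\overline{\varphi g\varphi\inv}
\]
is a continuous local homomorphism from $\Sym(W',F')$ to $\Sym(W,F)$, and
$\varphi\inv$ gives one in the other direction. Suppose $g$ is near the identity
and $k=\overline{\varphi g\varphi\inv}$. The point $gx$ is close to $x$ along $F'$
by \eqref{track}, and close to $\varphi\inv k\varphi(x)$ along $W'$ by Lemma
\ref{qi}. So $gx=[x,\varphi\inv k\varphi(x)]$, with the bracket taken for
$(W',F')$. By symmetry, the two local homomorphisms are mutually inverse.
\end{proof}

We denote the resulting isomorphism of Lie algebras by $\varphi_*$.

\section{Splittings} \label{splittings}

Let $X$ be an Anosov action of $G$ whose unstable foliation has a dense leaf
through $y_0$. The bundles $E^s$, $E^u$, and $E^s\oplus E^c$ are tangent to
foliations $\Ws$, $\Wu$, and $\Wcs$, and each leaf of $\Wcs$ is the union of the
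$G$-translates of a leaf of $\Ws$; see \cite{PS} and \cite{HPS}. Since $a$ is
central, $G$ permutes the leaves of $\Ws$ and of $\Wu$. So $g\mapsto X^g$ is a
continuous homomorphism into $\Sym=\Sym(\Wu,\Wcs)$. It is locally injective, and
we regard $\g$ as a subalgebra of $\s$.

\begin{proof}[Proof of Theorem \ref{split}]
Let $\epsilon$ be small, $k\in U_\epsilon$, and $x\in M$. Inside $\Wcs(x)$, the
$G$-orbits are uniformly transverse to $\Ws(x)$. By \eqref{track}, we may write
\[
    kx = X^\beta x', \qquad x'\in\Ws(x),
\]
where the distance from $\beta$ to the identity of $G$ and the stable distance
from $x'$ to $x$ are both $O(\epsilon)$. As $a$ is central, for $t\ge0$,
\begin{equation} \label{forward}
    a^t k x = X^\beta a^t x'
    \quad\text{and}\quad
    d(a^tx',a^tx) = O(e^{-ct}\epsilon),
\end{equation}
with $c>0$ and all constants uniform. It follows that
$\|a^tka^{-t}\|=O(\epsilon)$. Applying this along admissible paths gives $C'$
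such that
\[
    a^tU_\epsilon a^{-t}\subset U_{C'\epsilon}
    \quad\text{for all } t\ge0 \text{ and all small } \epsilon.
\]

Take an open ball $B$ about zero in $\s$ such that $\exp$ is a diffeomorphism on
a neighborhood of its closure. Choose $\epsilon$ with
$U_{C'\epsilon}\subset\exp B$, and then a ball $B'$ about zero with
$\exp B'\subset U_\epsilon$. For $t\ge0$, the connected set $\Ad(a^t)B'$ contains
zero and is mapped by $\exp$ into $\exp B$. It cannot meet $\partial B$, and so
it lies in $B$. Thus $\Ad(a^t)=e^{t\ad a}$ is bounded for $t\ge0$. Consequently
\[
    \s=\s_0\oplus\vv,
\]
where $\ad a$ is semisimple with purely imaginary eigenvalues on $\s_0$, and has
only eigenvalues of negative real part on $\vv$. Eigenvalues add under brackets,
so $\vv$ is a nilpotent ideal. Also $\g\subset\ker(\ad a)\subset\s_0$.

It remains to show that $\s_0\subset\g$. There are times $t_n\to\infty$ with
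$\Ad(a^{t_n})\to\id$ on $\s_0$. Let $w\in\s_0$ be small and put $k=\exp w$, so
that $a^{t_n}ka^{-t_n}\to k$. Apply \eqref{forward} with $x=a^{-t_n}y_0$ and
$t=t_n$. This gives
\[
    a^{t_n}ka^{-t_n}y_0 = X^{\beta_n}y_n,
\]
where $y_n\to y_0$ and the $\beta_n$ lie in a small compact neighborhood of the
identity. In the limit along a subsequence, $ky_0=X^\beta y_0$. If $w$ is small
enough, $(X^\beta)\inv k$ lies in $U_{\epsilon_0}$, and Lemma \ref{free} gives
$k=X^\beta$. Write $\beta=\exp w'$ with $w'\in\g$ small. Since $\exp$ is injective
near zero in $\s$, we have $w=w'\in\g$.
\end{proof}

Let $V=\exp\vv$, the connected subgroup of $\Sym$ with Lie algebra $\vv$.

\begin{remark}
For $v\in V$ we have $a^tva^{-t}\to\id$ as $t\to\infty$. So $v$ moves every point
within its stable leaf while taking unstable leaves to unstable leaves.
\end{remark}

The following normal form is the usual step in conjugating Cartan subalgebras of
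a solvable Lie algebra. For $z_0\in\g$, write $\vv=\vv_0\oplus\vv_1$, where
$\ad z_0$ is nilpotent on $\vv_0$ and invertible on $\vv_1$. Note that $\vv_0$ is
a subalgebra.

\begin{lemma} \label{normal}
If $z=z_0+w$ with $z_0\in\g$ and $w\in\vv$, then there is $v\in V$ with
$\Ad(v)z\in z_0+\vv_0$.
\end{lemma}

\begin{proof}
Let $\vv^1=\vv$ and $\vv^{j+1}=[\vv,\vv^j]$. Each $\vv^j$ is invariant under
$\ad z_0$, and so splits along $\vv_0\oplus\vv_1$. Suppose $z=z_0+w_0+w_1$ with
$w_0\in\vv_0$ and $w_1\in\vv_1\cap\vv^j$. Choose $u\in\vv_1\cap\vv^j$ with
$[z_0,u]=w_1$. Then
\[
    \Ad(\exp u)z \equiv z+[u,z_0] = z_0+w_0 \pmod{\vv^{j+1}}.
\]
The new element has the same form with $j+1$ in place of $j$. The process stops
because $\vv$ is nilpotent.
\end{proof}

\begin{prop} \label{conjugate}
Suppose $\s=\h\oplus\ww$, where $\h=\ker(\ad b)$ for some $b\in\s$, and $\ww$ is
an ideal on which all eigenvalues of $\ad b$ have negative real part. If $\g$ and
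$\h$ are unimodular, then $\Ad(v)\h=\g$ for some $v\in V$.
\end{prop}

\begin{proof}
Every eigenvalue of $\ad b$ on $\s$ is zero or has negative real part. The
quotient $\s/\vv\cong\g$ is unimodular, so the map that $\ad b$ induces on it has
trace zero. All eigenvalues of this map are therefore zero. As $\ad b$ is
nilpotent on $\s/\vv$ and invertible on $\ww$, we get $\ww\subset\vv$. Exchanging
the roles of the two splittings gives $\vv\subset\ww$. Thus $\vv=\ww$ and
$\dim\g=\dim\h$.

Write $b=b_0+w$ with $b_0\in\g$ and $w\in\vv$. The maps $\ad b$ and $\ad b_0$
agree on each quotient $\vv^j/\vv^{j+1}$, so $\ad b_0$ is invertible on $\vv$. By
Lemma \ref{normal}, $\Ad(v)b=b_0$ for some $v\in V$, and then
$\Ad(v)\h=\ker(\ad b_0)$. The map $\ad b_0$ preserves both $\g$ and $\vv$, so its
kernel lies in $\g$. Comparing dimensions finishes the proof.
\end{proof}

When $\vv_0\ne0$, the part of $z$ that cannot be conjugated away distorts the
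leaves only polynomially.

\begin{lemma} \label{poly}
Let $z_0\in\g$ and $w_0\in\vv_0$. Put $f=\exp(z_0+w_0)$ and $g=\exp z_0$. Then
$f^n=v_ng^n$ for $n\ge1$, where $\Lambda(v_n)$ and $\Lambda(v_n\inv)$ are bounded
by a polynomial in $n$.
\end{lemma}

\begin{proof}
Since $\vv_0$ is a nilpotent ideal in $\R z_0+\vv_0$, we can write $f=\exp(u)\,g$
with $u\in\vv_0$. Then
\[
    v_n=\exp(u_0)\exp(u_1)\cdots\exp(u_{n-1}),
    \qquad u_j=e^{j\ad z_0}u.
\]
As $\ad z_0$ is nilpotent on $\vv_0$, the norms of $u_0,\dots,u_{n-1}$ are
$O(n^m)$ for some $m$. The operators $\Ad(a^L)$ contract $\vv$ at an exponential
rate $c>0$. In a left-invariant metric on $\Sym$, the distance from
$a^Lv_na^{-L}$ to the identity is thus $O(e^{-cL}n^{m+1})$. We may choose an
integer $L=O(1+\log n)$ so that this element lies in $U_{r/4}$. By Lemma
\ref{qi}, there is a constant $Q$ with
\[
    \Lambda(v_n^{\pm1}) \le Q\,\Lambda(a^1)^L\,\Lambda(a^{-1})^L,
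\]
and the right side is at most polynomial in $n$.
\end{proof}

\section{Shadowing} \label{shadowing}

So far, we have identified systems only up to bounded motion along the leaves.
This motion is removed by a leafwise form of M.~Shub's argument for expanding
maps \cite{Shub}. A similar limit concludes the proofs in \cite{Burniol} and
\cite{Gogolev}.

\begin{lemma} \label{shadow}
Let $\varphi:N\to M$ be an equivalence from $W'$ to $W$. Suppose $T\in\Aut(W')$
satisfies
\[
    d_{W'}(T^{-n}x,T^{-n}y)\le A\theta^n d_{W'}(x,y) \quad (n\ge0)
\]
for some $A>0$ and $\theta<1$, and that $f\in\Aut(W)$ satisfies
$f\approx\varphi T\varphi\inv$. Then there is a unique map $\chi:M\to N$ with
$\chi\approx\varphi\inv$ and $\chi f=T\chi$. It is continuous and onto, and has
the following properties.
\begin{enumerate}
\item[(i)] If $k\in\Aut(W)$ commutes with $f$, $T'\in\Aut(W')$ commutes with $T$,
and $k\approx\varphi T'\varphi\inv$, then $\chi k=T'\chi$.
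\item[(ii)] There is $R>0$ such that $\chi x=\chi y$ implies that $x$ and $y$ lie
on one leaf and $d_W(x,y)\le R$.
\item[(iii)] If $x$ and $y$ lie on one leaf and $d_W(f^nx,f^ny)$ grows at most
polynomially as $n\to+\infty$, then $\chi x=\chi y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi_n=T^{-n}\varphi\inv f^n$. Since
$T\inv\varphi\inv f\approx\varphi\inv$, the points $\chi_nx$ and $\chi_{n+1}x$ lie
on one leaf at distance $O(\theta^n)$, uniformly in $x$. So $\chi_n$ converges
uniformly to a continuous map $\chi\approx\varphi\inv$ with $\chi f=T\chi$. A
uniform limit of homeomorphisms between compact spaces is onto. If $\chi'$ is
another solution, then
\[
    d_{W'}(\chi x,\chi'x)\le A\theta^n d_{W'}(\chi f^nx,\chi'f^nx)\to0,
\]
which proves uniqueness.

For (i), the map $(T')\inv\chi k$ is a solution, and so equals $\chi$. Item (ii)
follows from $\chi\approx\varphi\inv$ and $\Lambda(\varphi)<\infty$. For (iii),
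$\chi\approx\varphi\inv$ and $\Lambda(\varphi\inv)<\infty$ show that
$d_{W'}(\chi f^nx,\chi f^ny)$ grows at most polynomially. Then
\[
    d_{W'}(\chi x,\chi y)\le A\theta^n d_{W'}(\chi f^nx,\chi f^ny)\to0. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $G$ and $H$ are simply connected. Let $\varphi:N\to M$ be an
equivalence of the unstable foliations, and let $b\in\h$ be the central element
defining the unstable foliation of $Y$. Apply Theorem \ref{split} to both
actions. The isomorphism $\varphi_*$ carries the splitting for $Y$ to a second
splitting of the Lie algebra $\s$ of $X$. By Proposition \ref{conjugate}, there
is $v\in V$ such that $\Ad(v)\varphi_*$ maps $\h$ isomorphically onto $\g$. Let
$\alpha:H\to G$ be the corresponding isomorphism of groups.

The homomorphism $\bar Y$ of Proposition \ref{transport} has differential
$\varphi_*|_{\h}$. Hence $v\bar Y^hv\inv=X^{\alpha(h)}$ for all $h$. After
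replacing $\varphi$ by the equivalence $v\varphi$, we have
\[
    X^{\alpha(h)}\approx\varphi Y^h\varphi\inv \quad\text{for all } h\in H.
\]
Apply Lemma \ref{shadow} with $T=Y^{\exp b}$ and $f=X^{\alpha(\exp b)}$. Since
$b$ is central, (i) gives $\chi X^{\alpha(h)}=Y^h\chi$ for every $h$.

Suppose $\chi x=\chi y$. As $\alpha$ is onto, $\chi(a^tx)=\chi(a^ty)$ for all
$t$. By (ii), the unstable distance between $a^tx$ and $a^ty$ never exceeds $R$,
and so $x=y$. Thus $\chi$ is a homeomorphism. It induces the same bijection
between leaves as $\varphi\inv$, and $\psi=\chi\inv$ is the required conjugacy.
\end{proof}

\begin{remark}
The proof describes all equivalences. Each one is obtained from a conjugacy by
composing with a homeomorphism that preserves every leaf and with an element of
the nilpotent group $V$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{flows}]
Write $W=\Wu$ and let $\varphi$ be the given equivalence. Proposition
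\ref{transport} gives $z\in\s$ with $\exp(tz)\approx\varphi Y^t\varphi\inv$ for
each $t$. Using Lemma \ref{normal} and replacing $\varphi$ by $v\varphi$, we may
assume $z=z_0+w_0$ with $z_0\in\g$ and $w_0\in\vv_0$. Apply Lemma \ref{shadow}
with $T=Y^1$ and $f=\exp z$. By (i), $\chi\exp(tz)=Y^t\chi$ for all $t$. We must
show that $\chi$ is injective.

Suppose $\chi x=\chi y$. Then $\chi f^nx=\chi f^ny$, so
$d_W(f^nx,f^ny)\le R$ for all $n$ by (ii). Write $f^n=v_ng^n$ as in Lemma
\ref{poly}, and fix $m>0$. The maps $g$ and $a^m$ commute, and therefore
\[
    f^na^m = v_na^mg^n = (v_na^mv_n\inv)f^n.
\]
By Lemma \ref{poly}, $\Lambda(v_na^mv_n\inv)$ is at most polynomial in $n$. The
same then holds for $d_W(f^na^mx,f^na^my)$, and (iii) gives
$\chi(a^mx)=\chi(a^my)$. By (ii), $d_W(a^mx,a^my)\le R$. As $m$ is arbitrary,
$x=y$. This proves the first assertion.

Now let $G=\R\times K$ and write $z_0=\lambda a+\xi$ with $\xi$ in the Lie algebra
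of $K$. The compact group $K$ acts with uniformly bounded derivatives. If
$\lambda\le0$, then $\Lambda(g^n)$ is bounded for $n\ge0$, so $\Lambda(f^n)$ is at
most polynomial. By (iii), $\chi$ would be constant on leaves, contrary to its
injectivity. Hence $\lambda>0$. The operator $\ad\xi$ commutes with $\ad a$, and
its eigenvalues on $\s$ are purely imaginary because $K$ is compact. So all
eigenvalues of $\ad z_0$ on $\vv$ have negative real part. Then $\vv_0=0$, and
$\exp(tz)=X^{(\lambda t,\exp t\xi)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moduli}]
To a flow $Y$ and an equivalence $\varphi$, associate the generator of the
one-parameter group $\bar Y$ in Proposition \ref{transport}. Suppose
$(Y_1,\varphi_1)$ and $(Y_2,\varphi_2)$ have the same generator, and put
$\varphi=\varphi_1\inv\varphi_2$. Then
$Y_1^t\approx\varphi Y_2^t\varphi\inv$ for each $t$. Lemma \ref{shadow}, with
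$T=Y_2^1$ and $f=Y_1^1$, gives a continuous surjection $\chi$ with
$\chi Y_1^t=Y_2^t\chi$. It is injective by (ii), since $Y_1$ expands its leaves.
\end{proof}

\section{Examples} \label{examples}

Let $D$ be a central division algebra of degree three over $\Q$, and identify
$D\otimes\R$ with the algebra $M_3(\R)$ of real matrices. Let $\mathcal O$ be an
order in $D$, and $\mathcal O^1$ its group of elements of reduced norm one. Then
$\Gamma=\mathcal O^1\ltimes\mathcal O$ is a cocompact lattice in
\[
    L=\SL(3,\R)\ltimes M_3(\R),
\]
where the first factor acts by left multiplication. The group $L$ acts on
$M=\Gamma\backslash L$ by $X^g(x)=xg\inv$.

Write $M_3(\R)=E_1\oplus E_2\oplus E_3$, where $E_i$ consists of the matrices
supported in the $i$-th row. Let $A$ be the group of positive diagonal matrices
in $\SL(3,\R)$ and $U$ the group of upper triangular unipotent matrices. Let $W$
be the foliation of $M$ by orbits of $U\ltimes E_1$.

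This foliation has a dense leaf. Indeed, $M$ is a bundle over
$\mathcal O^1\backslash\SL(3,\R)$ with fiber the torus $M_3(\R)/\mathcal O$, and
$U$ has a dense orbit in the base \cite{Moore}. In the fiber over $g$, the orbits
of $E_1$ are translates of the space $gE_1$ of matrices with image in the line
$\R ge_1$. Each character of the fiber has the form
$m\mapsto e^{2\pi i\tr(\zeta m)}$ with $\zeta\in D$. If it is trivial on $gE_1$,
then $\zeta ge_1=0$, and so $\zeta=0$ because $D$ is a division algebra. Hence
the orbits of $E_1$ are dense in every fiber.

Now consider the elements
\[
    a=\diag(3,-1,-2) \quad\text{and}\quad b=\diag(1,0,-1).
\]
For both, the positive eigenspaces of the adjoint action add up to the Lie
algebra of $U\ltimes E_1$. The kernel of $\ad a$ is the Lie algebra of $A$, while
the kernel of $\ad b$ is that of $A\ltimes E_2$. We obtain Anosov actions of
$A\cong\R^2$ and of the five-dimensional group $A\ltimes E_2$, and $W$ is the
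unstable foliation of each. The second group is not unimodular. So that
hypothesis cannot be dropped from Theorem \ref{main}.

The same example shows that $\vv$ can be non-zero for an abelian action. The
subgroup $E_2$ normalizes $U\ltimes E_1$ and is contracted by $a$, so it lies in
the group $V$ of the $A$-action. Translation by a non-zero element of $E_2$ is an
equivalence from $W$ to itself that does not preserve the weak unstable
foliation. In Theorem \ref{main}, therefore, the conjugacy cannot always be
chosen to move leaves as the given equivalence does.

Finally, replace $D$ by a quaternion division algebra which splits over $\R$.
The construction then gives a seven-dimensional Anosov flow of the kind found by
P.~Tomter \cite{Tomter}. Again the unstable foliation has a dense leaf and
$E_2\subset V$. Translations by $E_2$ are stable holonomies taking strong
unstable leaves to strong unstable leaves, so the flow is $su$-degenerate in the
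sense of \cite{Gogolev}. By Theorem \ref{flows}, its unstable foliation still
determines it up to conjugacy and a constant rescaling of time.

\begin{thebibliography}{99}

\bibitem{Abe}
R.~Abe,
Geometric approach to rigidity of horocycles,
\emph{Tokyo J. Math.} 18 (1995), 271--283.

\bibitem{Benardete}
D.~Benardete,
Topological equivalence of flows on homogeneous spaces, and divergence of
one-parameter subgroups of Lie groups,
\emph{Trans. Amer. Math. Soc.} 306 (1988), 499--527.

\bibitem{Burniol}
S.~Burniol Clotet,
Rigidity of the unstable foliation,
arXiv:2511.22738.

\bibitem{GP}
A.~M.~Gleason and R.~S.~Palais,
On a class of transformation groups,
\emph{Amer. J. Math.} 79 (1957), 631--648.

\bibitem{Gogolev}
A.~Gogolev,
Rigidity from the strong unstable foliation for higher-dimensional Anosov and
partially hyperbolic flows,
arXiv:2609.38787.

\bibitem{HPS}
M.~W.~Hirsch, C.~C.~Pugh, and M.~Shub,
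\emph{Invariant manifolds},
Lecture Notes in Mathematics 583, Springer, 1977.

\bibitem{Marcus}
B.~Marcus,
Topological conjugacy of horocycle flows,
\emph{Amer. J. Math.} 105 (1983), 623--632.

\bibitem{Moore}
C.~C.~Moore,
Ergodicity of flows on homogeneous spaces,
\emph{Amer. J. Math.} 88 (1966), 154--178.

\bibitem{Plante}
J.~F.~Plante,
Anosov flows,
\emph{Amer. J. Math.} 94 (1972), 729--754.

\bibitem{PS}
C.~Pugh and M.~Shub,
Ergodicity of Anosov actions,
\emph{Invent. Math.} 15 (1972), 1--23.

\bibitem{Ratner}
M.~Ratner,
Rigidity of horocycle flows,
\emph{Ann. of Math.} 115 (1982), 597--614.

\bibitem{Shub}
M.~Shub,
Endomorphisms of compact differentiable manifolds,
\emph{Amer. J. Math.} 91 (1969), 175--199.

\bibitem{Tomter}
P.~Tomter,
Anosov flows on infra-homogeneous spaces,
in \emph{Global Analysis}, Proc. Sympos. Pure Math. 14,
Amer. Math. Soc., 1970, 299--327.

\bibitem{Witte}
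D.~Witte,
Topological equivalence of foliations of homogeneous spaces,
\emph{Trans. Amer. Math. Soc.} 317 (1990), 143--166.

\end{thebibliography}

\end{document}
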